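\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\EE{\mathbb E}
\def\PP{\mathbb P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Every finite transitive set fits in a cube of half-width
$(2+o(1))/\sqrt{\log d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a suitable orthonormal basis, a finite transitive set of unit
vectors in $\RR^d$ or $\CC^d$ has all its coordinates bounded by
$(2+o(1))/\sqrt{\log d}$. For every $k$, such a set also lies within
distance $O(1/\sqrt{\log(2d/k)})$ of a subspace of codimension $k$.
This settles two conjectures of Sah, Sawhney and Zhao, and determines
the optimal constant in a theorem of Green. The optimal constant in the
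second estimate is found as well, when $k$ and $d/k$ tend to infinity.
\end{abstract}

\section{Introduction}

Let $\FF$ be $\RR$ or $\CC$, and write $|\cdot|$ for the Euclidean norm
of $\FF^d$. A finite set $X$ of unit vectors is \emph{transitive} if it
is an orbit $Gv$ of a group $G$ of linear isometries. The group may be
assumed finite, by letting it act trivially on $X^\perp$. For a vector
$z$, and for a subspace $E$ with orthogonal projection $P_E$, put
$$ \|z\|=\max_{x\in X}|\langle x,z\rangle|,\qquad
   w(E)=\max_{x\in X}|P_Ex|=\max_{z\in E,\ |z|\le1}\|z\|. $$
The seminorm $\|\cdot\|$ is at most $|\cdot|$. The number $w(E)$ will
be called the \emph{width} of $E$. It is the radius of the smallest
cylinder around $E^\perp$ that contains $X$.

\medskip A general finite subset of the sphere can be arbitrarily
dense, but in high dimension a transitive one is nearly flat. Answering
a question of Zhao, Green \cite{G} proved that some line has width at
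most $C/\sqrt{\log d}$, and that this order is best possible.

\medskip Sah, Sawhney and Zhao \cite{SSZ} found a $k$-dimensional
subspace of width at most $C/\sqrt{\log(d/k)}$, under the restriction
$k\le d/(\log d)^C$. This order is again best possible. They made two
conjectures. One is that the restriction on $k$ is unnecessary. The
other is that there is a complete orthonormal basis of directions of
width $C/\sqrt{\log d}$, so that $X$ lies in a small cube. To the best
of my knowledge, no bound tending to zero was known for the cube.

\medskip Both conjectures are proved here. Theorem \ref{cube} gives an
orthonormal basis $u_1,\dots,u_d$ with
$$ \max_j\|u_j\|\le\frac{2+o(1)}{\sqrt{\log d}}. $$
The constant $2$ cannot be lowered even for a single direction, so it
is also the optimal constant in Green's theorem. Theorem \ref{paving}
splits $\FF^d$, for any $2\le t\le d$, into at most $t$ orthogonal
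subspaces of width at most $(\kappa+o(1))/\sqrt{\log t}$, where $o(1)$
depends only on $t$. Here
$$ \kappa=2\int_0^\infty\sqrt{T(\lambda)}\,d\lambda,\qquad
   T(\lambda)=\PP\{|\gamma|>\lambda\}, $$
and $\gamma$ is a standard Gaussian variable in $\FF$, with
$\EE|\gamma|^2=1$. Thus $\kappa=\sqrt{2\pi}$ over $\CC$, and
$\kappa\approx2.61$ over $\RR$. The choice $t=d/k$ gives the conjecture
on cylinders. The constant $\kappa$ is optimal when $k$ and $d/k$ are
both large. For fixed $k\ge2$ the optimal constant lies between $2$ and
$\kappa$, and is not determined here.

\medskip The method is taken from Klartag's work on Minkowski
symmetrizations \cite{K}. There, directions are chosen a whole
orthonormal basis at a time. A body is first enclosed in a standard
unconditional body, whose dual norm is expressed through the
non-increasing rearrangement. That norm is then estimated in a Walsh
basis with random signs, or in a random basis. The same scheme is
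followed below, with one change. A Walsh basis of the entire space may
be useless, as happens when $X$ is the vertex set of a cube. The
coordinates are therefore divided into groups, and a new basis is taken
within each group. Hardy's inequality selects the size of the groups,
and is the source of the constant $2$.

\medskip The first step supplies the unconditional body. Its
group-theoretic part follows Green \cite{G} and Collins \cite{C}, and
like their work it depends on the classification of finite simple
groups. The second step uses Walsh-type bases and produces the cube.
The third uses random bases and produces the cylinders. Averaging over
about $\log d$ scales already appears in \cite{G}, and random subspaces
at different scales in \cite{SSZ}.

\medskip The letters $c,C$ stand for positive universal constants,
which may change from line to line. Logarithms are natural, and
$(z_i^*)$ is the non-increasing rearrangement of $(|z_i|)$.

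\section{First Step: Reduction to an Unconditional Body}

Fix a finite transitive set $X=Gv\subset\FF^d$. Let $t$ be a parameter
with $t_0\le t\le d$, where $t_0$ is a sufficiently large universal
constant, and set
$$ L=\log t,\qquad M=e^{\sqrt L}. $$
So $M$ is much larger than any fixed power of $L$, and much smaller
than any fixed positive power of $t$. Call a set of integers
\emph{separated} if any two of its elements differ by at least $M$.

\begin{proposition}\label{reduction}
There is an orthogonal decomposition $\FF^d=V'\oplus V''$ with the
following properties.
\begin{enumerate}
\item[(i)] $V''$ is an orthogonal sum of at most $2L^4$ subspaces of
width at most $C/L$.
\item[(ii)] Either $V'=0$, or $d'=\dim V'\ge d/L^5$.
\item[(iii)] There are an orthonormal basis $f_1,\dots,f_{d'}$ of $V'$,
numbers $a_1\ge a_2\ge\dots\ge0$ with $\sum a_i^2\le1$, and vectors
$\xi_p$ in a Euclidean space with $|\xi_p|\le4M^{-1/4}$, such that
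\begin{equation}\label{domination}
\Big\|\sum_{p\in I}z_pf_p\Big\|\le\sum_{i\le\#I}a_iz_i^*
+\Big|\sum_{p\in I}z_p\xi_p\Big|
\end{equation}
for every separated $I\subset\{1,\dots,d'\}$ and every $z\in\FF^I$.
\end{enumerate}
\end{proposition}

Let $H$ be a finite group of isometries of an $m$-dimensional space
$V$. It is \emph{primitive} if it permutes the summands of no
orthogonal decomposition of $V$ into two or more non-zero subspaces.
Call it \emph{thin} if each of its orbits is covered by at most
$\exp(m/\log^8m)$ subspaces of dimension at most $2$. Let $\FF_0^n$ be
the space of vectors in $\FF^n$ with coordinate sum zero, on which
$S_n$ acts by permutations. The proof of the next lemma is postponed to
the end of the section.

\begin{lemma}\label{primitive}
Let $m$ be sufficiently large, and let $H$ be primitive and not thin.
Then $V$ is isometric to $\FF_0^n\otimes Y$, with $n\ge\sqrt m$, in
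such a way that every $h\in H$ equals $\sigma\otimes h'$ with
$\sigma\in S_n$. The maps $h'$ form a finite primitive group of
isometries of $Y$.
\end{lemma}

\begin{lemma}\label{thin}
Let $H'$ be a thin group on a space $Y$ of dimension $m\ge M$, and let
$q=\lceil L^4\rceil$. Divide a uniformly random orthonormal basis of
$Y$ into $q$ parts, of fixed sizes between $m/(2q)$ and $2m/q$, and let
$Y_1,\dots,Y_q$ be their spans. Then for every $y\in Y$,
$$ \EE\max_{j\le q}\max_{h'\in H'}|P_{Y_j}h'y|^2\le CL^{-4}|y|^2. $$
\end{lemma}

\emph{Proof:} Let $z$ be a unit vector. By concentration on the sphere
(see \cite{MS}),
$$ \PP\{|P_{Y_j}z|>\sqrt{2/q}+s\}\le2e^{-cms^2}\qquad(s>0). $$
Choose an orthonormal basis in each of the subspaces that cover $H'y$.
The maximum in the lemma is at most $2|y|^2$ times the maximum of
$|P_{Y_j}z|^2$ over $j$ and over these basis vectors $z$. There are at
most $2q\exp(m/\log^8m)$ pairs $(j,z)$, so the expectation of the
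latter maximum is at most
$$ C\Big(\frac1q+\frac{\log(2q)}m+\frac1{\log^8m}\Big)\le CL^{-4}. $$
\hfill$\square$

\medskip\emph{Proof of Proposition \ref{reduction}:} Among the
orthogonal decompositions $\FF^d=\bigoplus V_i$ into non-zero subspaces
permuted by $G$, take one with the most summands. The stabilizer of
each block $V_i$ acts primitively on it. Otherwise a finer
decomposition of $V_i$ could be transported to all blocks in its orbit.

Consider one orbit of blocks, and a block $V_1$ in it. Let $H$ be the
group induced on $V_1$ by its stabilizer. For each block $V_i$ in the
orbit fix $g_i\in G$ with $g_iV_1=V_i$, and put
$y_i=g_i^{-1}P_{V_i}v$. If $x=gv$ and $V_i=gV_{i'}$, then
\begin{equation}\label{transport}
g_i^{-1}P_{V_i}x=(g_i^{-1}gg_{i'})\,y_{i'}\in Hy_{i'},
\end{equation}
and $i\mapsto i'$ is a permutation of the orbit.

Apply Lemma \ref{primitive} to $V_1$, then to the factor $Y$, and so
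on, as long as the dimension is at least $M$ and the group is not thin.
This gives
\begin{equation}\label{tensor}
V_1=\FF_0^{n_1}\otimes\dots\otimes\FF_0^{n_s}\otimes Y,\qquad
h=\sigma_1\otimes\dots\otimes\sigma_s\otimes h'\quad(h\in H),
\end{equation}
where $s=0$ is allowed. Each application divides the dimension by at
least $16$. The $l$-th application is made in a dimension $m_l\ge M$,
and $n_l\ge\sqrt{m_l}$. Hence
\begin{equation}\label{summable}
\sum_{l\le s}n_l^{-1/2}\le2M^{-1/4}.
\end{equation}
In the end, either $\dim Y<M$, or $\dim Y\ge M$ and the maps $h'$ form
a thin group. Let $V'$ be the sum of the blocks in orbits of the first
kind, and $V''$ the sum of the remaining blocks.

\medskip\emph{The space $V''$.} For an orbit of the second kind, write
(\ref{tensor}) as $V_1=E\otimes Y$, and take $Y_1,\dots,Y_q$ as in
Lemma \ref{thin}. If $y=\sum_\nu b_\nu\otimes y^\nu$ with orthonormal
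$b_\nu\in E$, then
$|P_{E\otimes Y_j}hy|^2=\sum_\nu|P_{Y_j}h'y^\nu|^2$. Therefore
$$ \EE\max_j\max_{h\in H}|P_{E\otimes Y_j}hy|^2\le CL^{-4}|y|^2
   \qquad(y\in V_1). $$
Let $Z_j$ be the sum of the spaces $g_i(E\otimes Y_j)$ over all blocks
of all orbits of the second kind. By (\ref{transport}), with the sums
again extending over all these blocks,
$$ \EE\max_jw(Z_j)^2\le\sum_i\EE\max_j\max_h|P_{E\otimes Y_j}hy_i|^2
   \le CL^{-4}\sum_i|y_i|^2\le CL^{-4}. $$
Fix a suitable outcome. Then $V''=Z_1\oplus\dots\oplus Z_q$, and
\begin{equation}\label{Z}
w(Z_j)\le CL^{-2},\qquad\dim Z_j\ge\frac{\dim V''}{2q}.
\end{equation}
In particular (i) holds.

\medskip\emph{The space $V'$.} Identify each block of the first kind
with its $V_1$ by means of $g_i$, and enlarge it to a separate copy of
$\FF^{n_1}\otimes\dots\otimes\FF^{n_s}\otimes Y$. This places $\FF^d$
inside a larger Euclidean space. Each copy is the orthogonal sum of its
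\emph{cells} $\delta_{i_1}\otimes\dots\otimes\delta_{i_s}\otimes Y$,
where the $\delta_i$ are the standard unit vectors. By
(\ref{transport}) and (\ref{tensor}), the lengths of the projections of
$x$ onto the cells are the same for all $x\in X$, up to order. Let
$a_1\ge a_2\ge\dots$ be these lengths, followed by zeros. Then
$\sum a_i^2\le1$.

For $n\ge4$, let $\pi$ be the reflection exchanging $\delta_n$ and
$n^{-1/2}(1,\dots,1)$. The vectors $\pi\delta_i$, $i<n$, form an
orthonormal basis of $\FF_0^n$, and
$|\pi\delta_i-\delta_i|\le2/\sqrt n$. Let $y$ run through an
orthonormal basis of $Y$, let $i_l<n_l$, and consider in every block
the pairs
$$ f=\pi\delta_{i_1}\otimes\dots\otimes\pi\delta_{i_s}\otimes y,\qquad
   e=\delta_{i_1}\otimes\dots\otimes\delta_{i_s}\otimes y. $$
Number them $(f_p,e_p)$, so that the $e_p$ lying in one cell are
consecutive. The $f_p$ form an orthonormal basis of $V'$. By
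(\ref{summable}), the vectors $\xi_p=f_p-e_p$ have length at most
$4M^{-1/4}$. Cells have dimension less than $M$, so for a separated set
$I$ the vectors $e_p$, $p\in I$, lie in different cells. Thus the
$i$-th largest of the numbers $|\langle x,e_p\rangle|$, $p\in I$, is at
most $a_i$, for every $x\in X$. The rearrangement inequality now gives
(\ref{domination}).

\medskip\emph{The case $0<\dim V'<d/L^5$.} Here $V'$ will be absorbed
into $V''$, by a simple form of Olevskii's absorption scheme (see
\cite{B}). By (\ref{Z}), $\dim Z_j\ge d/(4q)\ge\dim V'$. Let
$r=\lceil L^2\rceil$, let $J_0$ be the identity of $V'$, and choose
isometric embeddings $J_j:V'\to Z_j$ for $1\le j\le r$. Take a real
orthogonal matrix $(o_{ij})_{i,j=0}^r$ with $o_{i0}=(r+1)^{-1/2}$ for
all $i$. The maps $\sum_jo_{ij}J_j$ are isometries with mutually
orthogonal ranges, which together span $\bigoplus_jJ_jV'$. By
(\ref{Z}), each range has width at most
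$$ (r+1)^{-1/2}+CL^{-2}\sum_{j\ge1}|o_{ij}|
   \le L^{-1}+CL^{-2}\sqrt r\le C/L. $$
These ranges, together with what is left of the $Z_j$, decompose all of
$\FF^d$ into at most $q+r+1\le2L^4$ subspaces of width at most $C/L$.
Redefine $V'=0$ and $V''=\FF^d$. \hfill$\square$

\bigskip Lemma \ref{primitive} is a variant of the dichotomy used in
\cite{G}. A proof is included because a stronger notion of thinness is
needed here, and so is the real case. It uses the following standard
facts.
\begin{enumerate}
\item[(a)] Let $K$ be a finite group with Fitting subgroup $F$ and
components (subnormal quasisimple subgroups) $Q_1,\dots,Q_s$. These
subgroups commute with one another, and the centralizer in $K$ of
$F^*=FQ_1\cdots Q_s$ is the center of $F^*$ (\cite{A}, Section 31).
\item[(b)] Every finite simple group is generated by two elements
\cite{AG}.
\item[(c)] If a quasisimple group $Q$ has a faithful complex
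irreducible representation of degree at most $m$, and $Q/Z(Q)$ is not
alternating, then $\log|Q/Z(Q)|\le C\log^2m$. This follows from the
classification and the degree bounds of \cite{LS}.
\item[(d)] If $Q$ is quasisimple, $Q/Z(Q)=A_n$ and $n$ is large, then a
faithful complex irreducible representation of $Q$ has degree at least
$n^2/5$, unless $Q=A_n$ and the representation is $\CC_0^n$
(\cite{R}, and \cite{S} for the double cover).
\end{enumerate}

\emph{Proof of Lemma \ref{primitive}:} The isotypic components of a
normal subgroup $N$ of $H$ are mutually orthogonal, and $H$ permutes
them. So there is only one. Consequently $N$ has a faithful complex
irreducible representation $\rho$ of degree at most $m$, and every
complex irreducible constituent of $V|_N$ is $\rho$ or $\bar\rho$.

Let $A$ be a maximal abelian normal subgroup of $H$. By the above it is
cyclic, and the eigenvalues of a generator lie in a set
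$\{\zeta,\bar\zeta\}$. Each $A$-orbit thus spans a subspace of
dimension at most $2$, and each $H$-orbit is covered by $|H/A|$ such
subspaces. Conjugation can only send the generator to itself or to its
inverse, so the centralizer $K$ of $A$ has index at most $2$ in $H$. By
the maximality of $A$, every abelian subgroup of $K$ which is normal in
$H$ is contained in $A$.

Apply (a) to $K$. The centers of $F$ and of $F^*$ equal $A$, and every
$Z(Q_i)$ lies in $A$. The nilpotent group $F$ has class at most $2$.
Otherwise the next to last non-trivial term of its lower central series
would be abelian, normal in $H$, and not central in $F$. A faithful
irreducible character $\chi$ of $F$ therefore vanishes off $A$, and
$|F/A|=\chi(1)^2\le m^2$.

The faithful irreducible representation of the normal subgroup
$Q_1\cdots Q_s$ is a tensor product of faithful irreducible
representations of the $Q_i$. Their degrees $m_i\ge2$ satisfy
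$\prod m_i\le m$, so $s\le\log_2m$. By (b), $F^*$ is generated by $A$
and at most $4\log_2m$ further elements.

An element $x\in F^*$ has at most $|F^*/A|^2$ conjugates under $K$.
Indeed, let $e\le|F^*/A|$ be its order modulo $A$. All conjugates of
$x$ have the same $e$-th power. So two conjugates in the same coset of
$A$ differ by an element $a\in A$ with $a^e=1$, and there are at most
$e$ such elements. An element of $K$ is determined modulo $A$ by its
action on the generators of $F^*$. Hence
\begin{equation}\label{order}
\log|H/A|\le\log2+8\log_2m\cdot
\Big(2\log m+\sum_{i\le s}\log|Q_i/Z(Q_i)|\Big).
\end{equation}

Suppose that no $Q_i/Z(Q_i)$ is an alternating group of degree greater
than $m/\log^{12}m$. By (c), each term of the sum in (\ref{order}) is
then at most $m/\log^{11}m$. So $\log|H/A|\le Cm/\log^9m$ and $H$ is
thin, contrary to the assumption.

Thus some $Q_i/Z(Q_i)$ is $A_n$ with $n>m/\log^{12}m\ge\sqrt m$. By
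(d), $Q_i=A_n$ and its representation is $\CC_0^n$. Since
$\prod m_j\le m$, there is only one such component, and so it is normal
in $H$. The representation $\RR_0^n$ is absolutely irreducible.
Therefore $V=\FF_0^n\otimes Y$, and the operators commuting with $A_n$
are those of the form $1\otimes h'$. Each $h\in H$ acts on $A_n$ as
conjugation by a unique $\sigma\in S_n$, whence $h=\sigma\otimes h'$.
The map $h\mapsto h'$ is a homomorphism. Its image is primitive, since
a decomposition of $Y$ permuted by it would give a decomposition of $V$
permuted by $H$. \hfill$\square$

\section{Second Step: Walsh Bases at the Right Scale}

This section takes $t=d$ in Proposition \ref{reduction}, and replaces
the basis $\{f_p\}$ of $V'$ by a union of Walsh-type bases.

\begin{theorem}\label{cube}
For every finite transitive set $X$ of unit vectors in $\FF^d$,
$d\ge2$, there is an orthonormal basis $u_1,\dots,u_d$ such that
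$$ |\langle x,u_j\rangle|\le\frac2{\sqrt{\log d}}+\frac C{\log d}
   \qquad(x\in X,\ 1\le j\le d). $$
On the other hand, there is a finite transitive set for which every
unit vector $u$ satisfies $\|u\|\ge2/\sqrt{\log d+6}$.
\end{theorem}

For the sequence $(a_i)$ of Proposition \ref{reduction}, and $s>0$, put
$$ S(s)=\int_0^sa_{\lceil u\rceil}\,du,\qquad
   \varphi(s)=\frac{S(s)}{\sqrt s}. $$
The function $S$ is non-decreasing and concave. For an integer $B$,
the number $\varphi(B)$ is the value of $\sum a_iz_i^*$ at a unit
vector with $B$ coordinates of equal modulus. Hardy's inequality gives
\begin{equation}\label{hardy}
\int_0^\infty\varphi(s)^2\,\frac{ds}s
=\int_0^\infty\Big(\frac{S(s)}s\Big)^2ds\le4\sum_ia_i^2\le4.
\end{equation}
Two lemmas are needed. The first is stated for general $t$, since the
next section uses it too.

\begin{lemma}\label{scale}
Let $t_0\le t\le d$ and $d'\ge d/L^5$. Let $\Phi\ge0$ be a function on
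$(0,\infty)$ such that $\sqrt s\,\Phi(s)$ is non-decreasing and
concave, and $\int_0^\infty\Phi(s)^2\,ds/s\le\beta^2$. Then
$\{1,\dots,d'\}$ can be partitioned into at most $2t/M^2$ separated
sets, the size $B$ of each of which satisfies
$$ B\ge M/2,\qquad\Phi(B)\le\beta\Big(\frac1{\sqrt L}+\frac CL\Big). $$
\end{lemma}

\emph{Proof:} The interval $[d'M^2/t,\ d'/M]$ has measure $L-3\sqrt L$
with respect to $ds/s$. So it contains a point $s$ with
$\Phi(s)\le\beta(L-3\sqrt L)^{-1/2}$. Note that $s\ge M^2/L^5\ge M$.
Let $N=\lceil d'/s\rceil$, so that $M\le N\le2t/M^2$, and partition
into residue classes modulo $N$. The classes are separated, and their
sizes satisfy $|B/s-1|\le2/M$. By monotonicity and concavity,
$$ \Phi(B)\le\max\{\sqrt{B/s},\sqrt{s/B}\}\,\Phi(s)
   \le(1+C/M)\,\Phi(s). $$
\hfill$\square$

\medskip The Walsh bases of \cite{K} exist in every dimension $B$, and
have coordinates bounded by $2/\sqrt B$. They would prove the theorem
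with a larger constant. To obtain the constant $2$, they are replaced
by truncated Hadamard matrices (compare \cite{JM}).

\begin{lemma}\label{walsh}
For every large $B$ there are real $B\times B$ matrices $U$ and $W$,
such that $U$ is orthogonal, $|W_{jp}|\le B^{-1/2}$ for all $j,p$, and
each row of $U-W$ has length at most $C/\log^2B$.
\end{lemma}

\emph{Proof:} By the prime number theorem for progressions, with its
classical error term, there is an integer $B'$ with
$B\le B'\le B(1+\log^{-4}B)$ such that $B'-1$ is a prime congruent to
$3$ modulo $4$. Paley's construction \cite{P} gives an orthogonal
matrix of order $B'$ with entries $\pm1/\sqrt{B'}$. Let $W$ be its
upper left $B\times B$ corner, and write $W=RU$ with $U$ orthogonal and
$R=(WW^T)^{1/2}$. Since $0\le R\le1$ as an operator,
$$ (U-W)(U-W)^T=(1-R)^2\le1-R^2=1-WW^T. $$
The diagonal entries on the right equal $1-B/B'\le\log^{-4}B$.
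\hfill$\square$

\medskip\emph{Proof of Theorem \ref{cube}:} For $d<t_0$ the first
assertion is trivial, if $C$ is large enough. Otherwise apply
Proposition \ref{reduction} with $t=d$. In $V''$, take any orthonormal
basis adapted to the decomposition in (i). If $V'\ne0$, apply Lemma
\ref{scale} with $\Phi=\varphi$ and $\beta=2$, as (\ref{hardy}) allows.

Let $I$ be a set of the partition, of size $B$. Take $U$ and $W$ from
Lemma \ref{walsh}, with columns indexed by $I$. For any signs
$\varepsilon_p$, the vectors
$$ u_j=\sum_{p\in I}U_{jp}\varepsilon_pf_p\qquad(1\le j\le B) $$
form an orthonormal basis of the span of $\{f_p\}_{p\in I}$. Since
$\log^2B\ge L/2$, inequality (\ref{domination}) gives
$$ \|u_j\|\le\Big\|\sum_{p\in I}W_{jp}\varepsilon_pf_p\Big\|+\frac CL
\le\varphi(B)+\Big|\sum_{p\in I}W_{jp}\varepsilon_p\xi_p\Big|
+\frac CL. $$
Choose the signs independently and uniformly. Khinchine's inequality in
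Hilbert space (see \cite{LT}) shows that
$$ \Big(\EE\Big|\sum_{p\in I}W_{jp}\varepsilon_p\xi_p\Big|^L\Big)^{1/L}
\le C\sqrt L\Big(\sum_{p\in I}W_{jp}^2|\xi_p|^2\Big)^{1/2}
\le C\sqrt L\,M^{-1/4}. $$
There are at most $d=e^L$ values of $j$. So for some choice of signs
all these sums have length at most $eC\sqrt L\,M^{-1/4}$, which is at
most $1/L$. Then $\|u_j\|\le2/\sqrt L+C/L$ for all $j$. Doing this for
every $I$ completes the basis.

\medskip For the second assertion, let $b$ be a non-zero vector with
$b_1\ge\dots\ge b_d\ge0$. Let $X_b$ be the orbit of $b/|b|$ under
permutations of the coordinates and changes of their signs. In the
complex case, replace the signs by roots of unity of a large order. For
this set,
\begin{equation}\label{example}
\|z\|\ge\frac\theta{|b|}\sum_ib_iz_i^*,
\end{equation}
where $\theta=1$ over $\RR$, and $\theta$ is as close to $1$ as desired
over $\CC$. Take $b_i=\sqrt i-\sqrt{i-1}$, a modification of the
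example $b_i=1/\sqrt i$ in \cite{G}. Then $|b|^2\le(\log d+5)/4$. With
$u_{d+1}^*=0$, the vector $u^*$ is the combination of the indicators of
$\{1,\dots,j\}$ with coefficients $u_j^*-u_{j+1}^*$. By the triangle
inequality,
$$ |u|\le\sum_j(u_j^*-u_{j+1}^*)\sqrt j=\sum_ib_iu_i^*, $$
and (\ref{example}) finishes the proof. \hfill$\square$

\medskip\emph{Remark:} It follows that the smallest possible radius of
a quotient $S^{d-1}/G$, over finite groups $G\subset O(d)$, is
$\frac\pi2-(2+o(1))/\sqrt{\log d}$. Here the radius of a metric space
is $\min_v\max_u\mathrm{dist}(u,v)$.

\section{Third Step: Random Bases and Cylinders}

A combination of many Walsh vectors need not be flat. To control whole
subspaces, the Walsh basis of each group is replaced by a random basis.

\begin{theorem}\label{paving}
Let $X$ be a finite transitive set of unit vectors in $\FF^d$, and let
$2\le t\le d$. Then $\FF^d$ is an orthogonal sum of at most $t$
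subspaces, each of width at most
$$ \frac\kappa{\sqrt{\log t}}+\frac C{\log t}. $$
\end{theorem}

If $t=d/k\ge2$, one of these subspaces has dimension at least $k$.
Since widths never exceed $1$, the following holds for all $k$.

\begin{corollary}\label{cylinder}
For every $1\le k\le d$, a finite transitive set of unit vectors in
$\FF^d$ lies within distance $C/\sqrt{\log(2d/k)}$ of a subspace of
codimension $k$. As $d/k\to\infty$, the constant $C$ may be replaced by
$\kappa+o(1)$.
\end{corollary}

\emph{Proof of Theorem \ref{paving}:} It may be assumed that
$t\ge t_0$, and that $V'\ne0$ in Proposition \ref{reduction}. Define
$$ \ell(s)=\frac1{\sqrt s}\int_0^\infty S(sT(\lambda))\,d\lambda
=\int_0^\infty\sqrt{T(\lambda)}\ \varphi(sT(\lambda))\,d\lambda. $$
The measure $ds/s$ is invariant under dilations. So (\ref{hardy}) and
Minkowski's integral inequality give
$\int_0^\infty\ell(s)^2\,ds/s\le\kappa^2$. The function
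$\sqrt s\,\ell(s)$ is non-decreasing and concave. Apply Lemma
\ref{scale} with $\Phi=\ell$ and $\beta=\kappa$.

Let $I$ be a set of the partition, of size $B$, and let $E_I$ be the
span of $\{f_p\}_{p\in I}$. Let $\gamma=(\gamma_p)_{p\in I}$ have
independent standard Gaussian coordinates, and let $N_\lambda$ be the
number of coordinates with $|\gamma_p|>\lambda$. Since $S$ is concave,
$$ \EE\sum_ia_i\gamma_i^*=\int_0^\infty\EE S(N_\lambda)\,d\lambda
\le\int_0^\infty S(BT(\lambda))\,d\lambda=\sqrt B\,\ell(B). $$
Also $\EE|\sum\gamma_p\xi_p|\le4M^{-1/4}\sqrt B$ and
$\EE|\gamma|\ge\sqrt{B-1}$. By (\ref{domination}), the mean $\mu$ of
$\|\cdot\|$ over the unit sphere of $E_I$ satisfies
$$ \mu=\frac{\EE\|\sum\gamma_pf_p\|}{\EE|\gamma|}
\le\sqrt{\frac B{B-1}}\,\big(\ell(B)+4M^{-1/4}\big)
\le\frac\kappa{\sqrt L}+\frac CL. $$

Let $r=\lceil L^3\rceil$. Split $E_I$ into $r$ orthogonal subspaces of
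dimension at most $2B/r$. In the unit sphere of each, fix a
$\frac1L$-net with at most $(3L)^{4B/r}$ points. Now apply a uniformly
random isometry of $E_I$ to the subspaces and to their nets. The
function $\|\cdot\|$ is $1$-Lipschitz. By concentration on the sphere,
the probability that $\|z\|>\mu+1/L$ at some point $z$ of the nets is
at most
$$ 2r\exp\Big(\frac{4B\log(3L)}{L^3}-\frac{cB}{L^2}\Big). $$
This is less than $1$, because $B\ge M/2$ and $t\ge t_0$. So $E_I$ is
an orthogonal sum of $r$ subspaces of width at most $\mu+2/L$.

Do this for every $I$, and add the subspaces that make up $V''$. The
total number of subspaces is at most $2tr/M^2+2L^4\le t$.
\hfill$\square$

\bigskip It remains to see that the passage from $2$ to $\kappa$ is
unavoidable.

\begin{proposition}\label{sharp}
For every $\varepsilon>0$, if $k$ and $d/k$ are sufficiently large,
there is a finite transitive set of unit vectors in $\FF^d$ for which
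every $k$-dimensional subspace has width at least
$(\kappa-\varepsilon)/\sqrt{\log(d/k)}$.
\end{proposition}

\emph{Proof:} Fix $R\ge1$ and $0<\eta<1$, and assume $k\ge R^2/\eta$.
Consider the set $X_b$, with
$$ b_i=\min\Big\{\frac R{\sqrt k},\ \sqrt{\frac{1+2\eta}i}\Big\},\qquad
   |b|^2\le R^2+(1+2\eta)\log\frac dk. $$
Let $E$ have dimension $k$, let $(P_{ij})$ be the matrix of $P_E$, and
put $\sigma_i=\sqrt{P_{ii}}\le1$. Then $\sum_i\sigma_i^2=k$ and
$\sum_j|P_{ij}|^2=\sigma_i^2$. Indices with $\sigma_i=0$ contribute
nothing below, and are omitted from the sums. A standard Gaussian
vector $z$ in $E$ has coordinates $z_i=\sigma_i\gamma_i$, where the
$\gamma_i$ are standard Gaussian variables with correlations
$P_{ij}/(\sigma_i\sigma_j)$. Define
$$ y_i=\frac{\sigma_i}{\sqrt k}\,\psi(|\gamma_i|),\qquad
   \psi(\lambda)=\min\{T(\lambda)^{-1/2},R\}. $$
Then $|y|\le R$, and
\begin{equation}\label{pairing}
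\EE\sum_iy_i|z_i|=\kappa_R\sqrt k,\qquad
\kappa_R=\EE\,|\gamma|\,\psi(|\gamma|),
\end{equation}
with $\gamma$ a standard Gaussian variable. As $R\to\infty$, the number
$\kappa_R$ increases to
$\int_0^\infty\lambda\,d(-2\sqrt{T(\lambda)})=\kappa$. The aim is to
show that $y^*$ is almost dominated by $b$.

For $\tau>0$ let $N(\tau)=\#\{i:y_i>\tau\}$ and
$p_i=\PP\{y_i>\tau\}$. The variable $T(|\gamma_i|)$ is uniform on
$[0,1]$, so $p_i\le\sigma_i^2/(k\tau^2)$ and
$\EE N(\tau)\le\tau^{-2}$. Moreover, $p_i=0$ unless
$\sigma_i^2>k\tau^2/R^2$.

If two jointly Gaussian standard variables have correlation $\rho$,
then functions of their moduli have correlation at most $|\rho|^2$.
This follows from the Hermite expansion, in which an even function has
no term of degree one. Hence
$$ \mathrm{Var}\,N(\tau)
\le\sum_{i,j}|P_{ij}|^2\,\frac{\sqrt{p_i}}{\sigma_i^2}\,
\frac{\sqrt{p_j}}{\sigma_j^2}
\le\sum_{i,j}|P_{ij}|^2\frac{p_i}{\sigma_i^4}
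=\sum_i\frac{p_i}{\sigma_i^2}\le\frac{R^2}{k\tau^2}\,\EE N(\tau). $$

Let $N_b(\tau)=\#\{i:b_i>\tau\}$. For $\tau\ge R/\sqrt k$ one has
$N(\tau)=0$. For smaller $\tau$ one has $\eta\tau^{-2}\ge1$, and so
$N_b(\tau)\ge\min\{d,(1+\eta)\tau^{-2}\}$. Since $N(\tau)\le d$, in
both cases
$$ \big(N(\tau)-N_b(\tau)\big)_+
\le\big(N(\tau)-\EE N(\tau)-\eta\tau^{-2}\big)_+
\le\frac{\tau^2}{4\eta}\big(N(\tau)-\EE N(\tau)\big)^2. $$
Both $y^*$ and $b$ are non-increasing, so
\begin{align*}
\EE\sum_i(y_i^*-b_i)_+^2
&\le\EE\sum_i\big((y_i^*)^2-b_i^2\big)_+
=\int_0^\infty2\tau\,\EE\big(N(\tau)-N_b(\tau)\big)_+\,d\tau\\
&\le\frac{R^2}{4\eta k}\int_0^\infty2\tau\,\EE N(\tau)\,d\tau
=\frac{R^2}{4\eta k}\,\EE|y|^2\le\frac{R^4}{4\eta k}.
\end{align*}
Now $\sum y_i|z_i|\le\sum b_iz_i^*+|(y^*-b)_+|\,|z|$, and
$\EE|z|^2=k$. By (\ref{pairing}) and the Cauchy--Schwarz inequality,
$$ \EE\sum_ib_iz_i^*\ge\sqrt k\,
\Big(\kappa_R-\frac{R^2}{2\sqrt{\eta k}}\Big). $$
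On the other hand, $\EE\|z\|\le w(E)\,\EE|z|\le w(E)\sqrt k$. Together
with (\ref{example}), this yields
$$ w(E)\ge\theta\,
\frac{\kappa_R-R^2/(2\sqrt{\eta k})}{\sqrt{R^2+(1+2\eta)\log(d/k)}}. $$
Choose $R$ large, $\eta$ small and $\theta$ close to $1$, all in terms
of $\varepsilon$, and then take $k$ and $d/k$ large. \hfill$\square$

\end{document}
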